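# Global stability of viscous shock waves for a viscous radiative and reactive gas with arbitrarily large initial perturbation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the one-dimensional compressible Navier–Stokes system for a heat-conducting, radiative and reactive gas. The ideal polytropic gas with constant transport coefficients is included. We prove that a weak viscous shock wave attracts, up to a shift, every solution whose initial data differ from it by an $H^1$ function. The admissible shock strength does not depend on the perturbation, and the radiation constant need not be small. Moreover, the relative entropy never exceeds a fixed multiple of its initial value, so the stability is uniform in the vanishing dissipation limit. The main tool is a Lyapunov functional obtained by minimizing a weighted relative entropy over all monotone reparametrizations of the shock profile.

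## 1. Introduction

In Lagrangian coordinates, the one-dimensional motion of a viscous radiative and reactive gas is governed by (see [1, 3, 16])

$$
\begin{aligned}
v_t-u_x&=0,\\
u_t+p_x&=\Big(\frac{\mu u_x}{v}\Big)_x,\\
\Big(e+\frac{u^2}{2}\Big)_t+(up)_x&=\Big(\frac{\mu uu_x+\kappa\theta_x}{v}\Big)_x+\lambda\phi z,\\
z_t&=\Big(\frac{dz_x}{v^2}\Big)_x-\phi z,
\end{aligned}\tag{1.1}
$$

for $t>0$ and $x\in\mathbb R$. We write $U=(v,u,\theta)$ for the specific volume, velocity and absolute temperature, and $z$ for the mass fraction of the reactant. The pressure, internal energy, entropy, heat conductivity and reaction rate are

$$
\begin{gathered}
p=\frac{R\theta}{v}+\frac{a\theta^4}{3},\qquad e=C_v\theta+av\theta^4,\qquad s=C_v\ln\theta+\frac43av\theta^3+R\ln v,\\
\kappa=\kappa_1+\kappa_2v\theta^b,\qquad \phi=K\theta^\beta\exp(-A/\theta).
\end{gathered}\tag{1.2}
$$

The constants $R,C_v,\mu,\kappa_1,d,\lambda,K,A$ are positive, and $a,\kappa_2,b,\beta$ are nonnegative. We put $b=0$ if $\kappa_2=0$. As functions of $(v,s)$, the pressure and temperature are denoted by $\tilde p$ and $\tilde\theta$. For $a=\kappa_2=0$ and $z\equiv0$, (1.1) is the classical Navier–Stokes–Fourier system. The initial condition is

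$$
(U,z)(0,x)=(U_0,z_0)(x)\to(U_\pm,0)\quad\text{as }x\to\pm\infty.\tag{1.3}
$$

One expects the solution to approach the viscous counterpart of the Riemann solution joining $U_-$ to $U_+$, however large the initial perturbation is. The results closest to this paper are the following.

- For $U_-=U_+$, large solutions exist globally and converge to the constant state. See [13, 5, 14] for the ideal gas and [16] for (1.1).

- For the ideal gas, rarefaction waves are stable under large perturbations if the adiabatic exponent is close to one [20]. The same holds for weak contact waves and their superpositions with rarefaction waves [4]; see also [15, 22]. Gong, He and Liao [3] treated weak rarefaction waves of (1.1) for small $a$, with $b>2$ and $0\le\beta<b+3$. In [3, 4, 15, 20] the required smallness depends on the size of the perturbation.

- Weak viscous shocks of a heat-conducting gas are stable under small perturbations [11, 17, 19, 10], and under a special class of large ones [21]. The very recent preprint [23] also concerns large perturbations of Navier–Stokes shocks. We have not seen its statements, so we neither use it nor compare with it.

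- For barotropic flow, Kang and Vasseur [7, 8] proved that a weighted relative entropy around a weak shock decreases, up to a shift, for perturbations of any size. They use an effective velocity that moves the diffusion into the mass equation. Eo, Eun and Kang [2] obtained such an estimate for the Brenner–Navier–Stokes–Fourier system, which contains a mass diffusion, with coefficients growing like $\theta^2$. System (1.1) has no mass diffusion.

Our purpose is to prove the expected behavior for a weak shock of (1.1), with no restriction on the perturbation. Put $m=1$ if $a=0$ and $m=4$ if $a>0$. We assume throughout that

$$
0\le\beta\le b+2m,\qquad\text{and}\qquad \kappa_2>0,\ b\ge2\ \text{ if }a>0.\tag{1.4}
$$

We fix a state $U_+$ with $v_+,\theta_+>0$ at which the acoustic fields are genuinely nonlinear:

$$
\tilde p_{vv}(v_+,s_+)>0.\tag{1.5}
$$

With $\Gamma=vp_\theta/e_\theta$, which lies between $1/3$ and $R/C_v$, one computes

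$$
\tilde p_{vv}=\frac{\theta}{v^3}\Big[R(\Gamma+1)(\Gamma+2)+\frac43av\theta^3\Gamma^2(10-9\Gamma)\Big].
$$

Thus (1.5) holds at every state if $a=0$ or $C_v\ge R$, in particular for the physical value $C_v=\frac32R$.

For small $\delta>0$, let $U_-$ be the state on the 3-shock curve through $U_+$ with $v_-=v_+-\delta$, and let $\sigma>0$ be the shock speed. Then (1.1) has a traveling wave $(U^S(x-\sigma t),0)$ with $U^S(\pm\infty)=U_\pm$; see Lemma 2.1. Shocks of the first family are covered by the reflection $(x,u)\mapsto(-x,-u)$.

**Theorem 1.1.** *Assume (1.4) and (1.5). There is $\delta_0>0$, depending only on $U_+$ and the constants in (1.1)–(1.2), with the following property. Suppose that $0<\delta\le\delta_0$ and that*

- *$U_0-U^S\in H^1(\mathbb R)$, $\inf v_0>0$ and $\inf\theta_0>0$;*
- *$z_0\in H^1(\mathbb R)\cap L^1(\mathbb R)$ and $0\le z_0\le1$.*

*Then (1.1)–(1.3) has a unique global strong solution. For a constant $C$ independent of $t$ and $x$,*

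$$
C^{-1}\le v,\theta\le C,\qquad 0\le z\le1,\qquad \|(U_x,z_x)(t)\|_{L^2}\le C.\tag{1.6}
$$

*Moreover, there is a Lipschitz function $X$, with $\dot X(t)\to0$ and $X(t)=O(\sqrt t)$ as $t\to\infty$, such that*

$$
\lim_{t\to\infty}\sup_{x\in\mathbb R}\Big(\big|U(t,x)-U^S(x-\sigma t-X(t))\big|+z(t,x)\Big)=0.\tag{1.7}
$$

The second result is a stability estimate whose constants do not depend on the data. With $\Phi(r)=r-\ln r-1$, the relative entropy is

$$
\begin{aligned}
\eta(U|\bar U)&=e-\bar e-\bar\theta(s-\bar s)+\bar p(v-\bar v)+\tfrac12(u-\bar u)^2\\
&=C_v\bar\theta\,\Phi\Big(\frac\theta{\bar\theta}\Big)+R\bar\theta\,\Phi\Big(\frac v{\bar v}\Big)+\frac{(u-\bar u)^2}2+\frac{av}3(\theta-\bar\theta)^2(3\theta^2+2\theta\bar\theta+\bar\theta^2).
\end{aligned}\tag{1.8}
$$

**Theorem 1.2.** *In the setting of Theorem 1.1, let $E_0=\int_{\mathbb R}\big(\eta(U_0|U^S)+z_0\big)dx$. For every $t\ge0$ there is $X_0(t)\in\mathbb R$ such that*

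$$
\int_{\mathbb R}\eta\big(U(t,x)\,\big|\,U^S(x-\sigma t-X_0(t))\big)dx\le C_0E_0,\qquad |X_0(t)|\le C_\delta\Big(E_0+\sqrt{E_0(1+t)}\Big).\tag{1.9}
$$

*Here $C_0$ depends only on $U_+$ and the constants in (1.1)–(1.2), and $C_\delta$ depends in addition only on $\delta$.*

**Remark 1.1.**

- One fixed shock attracts all $H^1$ perturbations. We impose no zero-mass condition on $U_0-U^S$, no smallness on $a$ or $R/C_v$, and no joint convexity on $\tilde p(v,s)$. The range (1.4) contains that of [3].

- The constants $\delta_0,C_0,C_\delta$ do not depend on $K$. Replace $(\mu,\kappa,d)$ by $\epsilon(\mu,\kappa,d)$ and rescale $(t,x)$ by $\epsilon$. Then (1.9) holds with the same constants, with $U^S(\cdot/\epsilon)$ in place of $U^S$ and $\epsilon+t$ in place of $1+t$. This is the uniform stability of [8, 2], now for the Navier–Stokes–Fourier system itself.

- Strong shocks and composite wave patterns are not treated here.

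There are two main difficulties. First, the shock is compressive, and without diffusion in $v$ the entropy dissipation does not control the resulting terms. Second, the entropy controls neither the pressure where $v$ is small nor the heat flux in a hot layer surrounded by near vacuum. Pointwise bounds cannot be used at this stage, since they depend on the data. Our strategy is as follows.

- We parametrize the shock orbit as $\bar U(y)$, $0\le y\le1$, and use the weight $1+\alpha y$, as in [7]. We then compare the solution with $\bar U(y(x))$, where the increasing function $y(x)$ minimizes the relative entropy plus an entropic penalty. A space-dependent shift of a different kind appears in [9].

- The Euler–Lagrange equation gives an exponential formula for $y_x$, resembling the Hopf–Cole transformation. It produces a damping term stronger than the compression. For one value of the penalty parameter it also cancels the leading cubic term. No Poincaré inequality is needed.

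- The penalty contains a one-sided maximal function of $v$. This makes $y_x$ exponentially small wherever the fluxes are out of control.

Section 2 contains preliminary facts. The functional is constructed in Section 3, and Section 4 shows that it decreases. Sections 5 and 6 give the uniform bounds on $v$ and $\theta$. The theorems are proved in Section 7.

**Notations.** Integrals without limits are over $\mathbb R$ with respect to $x$. The norms of $L^2(\mathbb R)$ and $L^q(\mathbb R)$ are $\|\cdot\|$ and $\|\cdot\|_q$. In Sections 2–4, the positive constants $c,C$, and those implied by $\lesssim$, $\sim$ and $O(\cdot)$, depend only on $U_+$ and the constants in (1.1)–(1.2). Constants $C_\alpha$ may also depend on $\alpha$. From Section 5 on, constants may depend on $\delta$ and the initial data, but never on time.

## 2. Preliminaries

Evaluating at $U_+$, define the positive numbers

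$$
\sigma_0=\sqrt{-\tilde p_v}=\Big(-p_v+\frac{\theta p_\theta^2}{e_\theta}\Big)^{1/2},\qquad \gamma_0=\sigma_0\tilde p_{vv},\qquad \mu_0=\frac1v\Big(\mu\sigma_0^2+\frac{\kappa\theta p_\theta^2}{e_\theta^2}\Big).
$$

The following description of the profile is classical, cf. [18]. A bar denotes evaluation at $\bar U(y)$, and a prime on a function of $y$ denotes $d/dy$.

**Lemma 2.1.** *For small $\delta$ there are $C^2$ functions $\bar U$ and $k$ on $[0,1]$ such that $U^S=\bar U(Y)$, where $Y_x=k(Y)$ and $Y(0)=\frac12$. They satisfy*

$$
\begin{gathered}
\bar v=v_-+\delta y,\qquad \bar u=u_--\sigma\delta y,\qquad \sigma=\sigma_0+O(\delta),\\
|\bar U'|\lesssim\delta,\qquad |\bar U''|+|\bar s'|\lesssim\delta^2,\qquad k(0)=k(1)=0,\qquad -k''\sim\delta.
\end{gathered}\tag{2.1}
$$

*With $\mu_1=\mu\bar u'/\bar v$ and $\mu_2=\bar\kappa\bar\theta'/\bar v$,*

$$
\bar p'-\sigma\bar u'=(\mu_1k)',\qquad -\sigma\bar\theta\bar s'=\mu_1k\bar u'+(\mu_2k)'.\tag{2.2}
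$$

*Proof.* A traveling wave ending at $U_+$ satisfies $u=u_+-\sigma(v-v_+)$ and

$$
-\frac{\sigma\mu}{v}v_x=p-p_++\sigma^2(v-v_+),\qquad -\frac{\kappa}{\sigma v}\theta_x=e-e_++p_+(v-v_+)-\frac{\sigma^2}2(v-v_+)^2.
$$

For $\sigma=\sigma_0$, the linearization at $(v_+,\theta_+)$ has one negative eigenvalue and a kernel tangent to the isentrope. Regard $\sigma$ as a parameter. There is a $C^3$ center manifold $\theta=\hat\theta(v,\sigma)$, containing all nearby equilibria, on which $v_x=f(v,\sigma)$.

At $\sigma=\sigma_0$, subtract $(p_\theta/e_\theta)(U_+)$ times the second equation from the first. The new right side has no linear part, so to second order it may be evaluated on the isentrope. This gives

$$
-\Big(\frac{\mu_0}{\sigma_0}+O(|v-v_+|)\Big)f=\frac12\tilde p_{vv}(v_+,s_+)(v-v_+)^2+O(|v-v_+|^3).
$$

Hence $f_{vv}(v_+,\sigma_0)=-\gamma_0/\mu_0<0$. By the Rankine–Hugoniot conditions, $U_\pm$ are equilibria. So $\bar\theta=\hat\theta(\bar v,\sigma)$ and $k=\delta^{-1}f(\bar v,\sigma)$ satisfy (2.1). The identities (2.2) are the momentum and entropy equations, written with $\partial_x=k\,\partial_y$. ∎

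In particular, $k\sim\delta y(1-y)$, $|k'|\lesssim\delta$, $|\mu_1'|+|\mu_2'|\lesssim\delta^2$, and

$$
(\bar p',\mu_1,\mu_2)=-\delta\Big(\sigma_0^2,\ \frac{\mu\sigma_0}{v},\ \frac{\kappa\theta p_\theta}{ve_\theta}\Big)\Big|_{U_+}+O(\delta^2).\tag{2.3}
$$

For any state $U$ and any point $\bar U$ of the orbit, write $\eta=\eta(U|\bar U)$ and

$$
(\varphi,\psi,\chi,\xi)=(v-\bar v,\,u-\bar u,\,\theta-\bar\theta,\,s-\bar s),\qquad \ell=\ln\frac\theta{\bar\theta},\qquad \varrho=\min\{|\psi|+|\ell|,1\}.
$$

From (1.8), $\eta\sim|(\varphi,\psi,\xi)|^2\sim|U-\bar U|^2$ when $\eta\le1$. For all states,

$$
\begin{gathered}
1+\eta\sim1+v+\theta+av\theta^4+\psi^2+|\ln v|+|\ln\theta|,\\
|\varphi|+|\psi|+|\xi|\lesssim\sqrt\eta+\eta,\qquad (1+v)\varrho^2\lesssim\eta.
\end{gathered}\tag{2.4}
$$

Consequently,

$$
\eta(U|\bar U(y_1))\lesssim\eta(U|\bar U(y_2))+\delta^2|y_1-y_2|^2.\tag{2.5}
$$

Let $f^*$ be the uncentered Hardy–Littlewood maximal function of $f$. It satisfies the weak type inequality $|\{f^*>\tau\}|\le2\|f\|_1/\tau$, and hence Kolmogorov's inequality $\int_E\sqrt{f^*}\lesssim(|E|\,\|f\|_1)^{1/2}$. Apply the latter to the sets $\{h>\tau\}$ for a function $h\ge0$, and integrate over $0<\tau<\|h\|_\infty$. By the Cauchy–Schwarz inequality,

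$$
\int h\sqrt{f^*}\lesssim\big(\|h\|_\infty\|h\|_1\|f\|_1\big)^{1/2}.\tag{2.6}
$$

A *strong solution* on $[0,T]$ is one with $\inf v>0$, $\inf\theta>0$ and

$$
(U-U^S,z)\in C([0,T];H^1),\qquad (u_x,\theta_x,z_x)\in L^2(0,T;H^1),\qquad z\in C([0,T];L^1).
$$

By the standard local theory (cf. [3, Lemma 2.3]), a unique strong solution exists for a time controlled by $\|(U_0-U^S,z_0)\|_{H^1}$, $\inf v_0$ and $\inf\theta_0$. The maximum principle and integration of the last equation in (1.1) give

$$
0\le z\le1,\qquad \frac d{dt}\int z=-\int\phi z.\tag{2.7}
$$

## 3. A relative entropy with an adaptive profile

We use a small parameter $\alpha>0$, to be fixed in Section 4. We always assume that $\delta$ is small in terms of $\alpha$, and in particular that $\delta\le\alpha^2$. Put

$$
\omega(y)=1+\alpha y,\qquad \varepsilon=\frac{3\mu_0\sigma_0^2}{\gamma_0}\,\delta.\tag{3.1}
$$

In this section $U$ is any function of $x$ with $U-U^S\in H^1$, $\inf v>0$ and $\inf\theta>0$. Let $\Lambda(\tau)=4\min\{\tau,1-\tau\}$, and define

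$$
v^h(x)=\int_0^1\Lambda(\tau)v(x+h\tau)\,d\tau,\qquad L=\max\Big\{1,\ \frac{v_+}{2v},\ \max_{0\le h\le1}\frac{v^h}{2v_+}\Big\},\qquad g=\exp(1-L).
$$

The function $L-1$ is continuous and compactly supported. Since $\Lambda\ge1$ on $[\frac14,\frac34]$, summation over dyadic scales gives the second of the following bounds; the other two are immediate:

$$
v+\frac1v\lesssim L,\qquad \int_x^{x+h}v\lesssim hL(x)\quad(0<h\le\tfrac12),\qquad gL^n\le C_n\quad(n\ge0).\tag{3.2}
$$

Let $\mathcal Y$ be the set of functions $y(x)=\int_{-\infty}^xf$, where $f$ is a probability density. Let

$$
H(f,k)=f\ln(f/k)-f+k\ \ge\ (\sqrt f-\sqrt k)^2,
$$

with $H(0,k)=k$. Our functional is $\mathcal F(U)=\inf_{y\in\mathcal Y}J(U,y)$, where

$$
J(U,y)=\int\omega(y)\,\eta(U|\bar U(y))+\varepsilon\int\big[H(y_x,k(y))+(L-1)y_x\big].\tag{3.3}
$$

All terms are nonnegative. Since $\bar e'=\bar\theta\bar s'-\bar p\bar v'$, we have

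$$
P:=\partial_y\big[\omega(y)\eta(U|\bar U(y))\big]=\alpha\eta+\omega(\bar p'\varphi-\bar u'\psi-\bar\theta'\xi),\qquad |P-\alpha\eta|\lesssim\delta(\sqrt\eta+\eta).\tag{3.4}
$$

**Lemma 3.1.** *The infimum is attained. Every minimizer satisfies $y_x=g\pi$, where $\pi\in C^1\cap W^{1,1}$ is a positive function and*

$$
\varepsilon\pi_x=\pi\big(P+\varepsilon k'(y)\big).\tag{3.5}
$$

*Proof.* Bounds in this proof may depend on $U$ and $\delta$. We have $J(U,Y)<\infty$. Along a minimizing sequence, $\|y-Y\|$ is bounded. So is $\int y(1-y)$, because $k\le2y_x+2H$. Hence $\int|x|y_x$ is bounded.

With $F(x,y)=\omega(y)\eta(U(x)|\bar U(y))+\varepsilon k(y)$ and $S(f)=\int f\ln(f/g)$,

$$
J(U,y)=\int F(x,y)+\varepsilon S(y_x)-\varepsilon\Big(1+\int_0^1\ln k\,dy\Big).
$$

Thus the densities $y_x$ have bounded first moment and bounded entropy. A subsequence converges weakly in $L^1$, and the corresponding $y$ converge uniformly. By Fatou's lemma and the joint convexity of $H$, the limit is a minimizer.

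Let $y$ be a minimizer, and put $G(x)=-\int_0^xF_y(x',y(x'))\,dx'$. This is a Lipschitz $C^1$ function. Let $f$ be a bounded, compactly supported probability density. Compare $y_x$ with $(1-\tau)y_x+\tau f$, use the convexity of $S$, and let $\tau\downarrow0$. After an integration by parts,

$$
\int Gy_x+\varepsilon S(y_x)\le\int Gf+\varepsilon S(f).
$$

Choose $f=Z_n^{-1}g\exp(-G/\varepsilon)\mathbf 1_{[-n,n]}$, where $Z_n$ normalizes $f$. The right side is then $-\varepsilon\ln Z_n$, so $Z=\lim Z_n$ is finite. With $\pi=Z^{-1}\exp(-G/\varepsilon)$ we obtain $\int y_x\ln\big(y_x/(g\pi)\big)\le0$. Both $y_x$ and $g\pi$ are probability densities, so they coincide. Finally, $\pi\in W^{1,1}$ because $1/g$ and $F_y$ are bounded. ∎

From now on $y$ is any minimizer and $\bar U=\bar U(y(x))$. Define

$$
\begin{gathered}
\nu=\eta\mathbf 1_{\{\eta>\alpha^2\}},\qquad \Omega=\{\eta>\alpha^2\}\cup\{L>1\},\\
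I=\int\pi\eta,\qquad N=\int\pi\nu,\qquad \mathcal E(x)=\int_x^{x+1}\nu,\qquad W=\exp\mathcal E.
\end{gathered}
$$

The next lemma shows that the perturbation is small on average with respect to $\pi$, whatever $U$ is.

**Lemma 3.2.** *We have*

$$
\int\pi\le2,\qquad \|\pi\|_\infty\lesssim\frac\delta\alpha,\qquad N\le I\lesssim\frac{\delta^2}{\alpha^2},\tag{3.6}
$$

$$
\|\pi W\|_\infty\le C_\alpha\delta,\qquad \int_\Omega\pi(1+\eta)W^2\le C_\alpha N,\tag{3.7}
$$

$$
\|\pi-k(y)\|_\infty\le C_\alpha\sqrt I.\tag{3.8}
$$

*Proof.* By (3.4),

$$
P+\varepsilon k'\ge\tfrac34\alpha\eta-C\delta^2/\alpha.\tag{3.9}
$$

Since $\delta/\alpha$ is small, (3.5) implies

$$
\pi(x)\le2\pi(x')\exp\Big(-3\int_x^{x'}\nu\Big)\qquad\text{for }x\le x'\le x+1.\tag{3.10}
$$

Suppose that $L(x)>1$ and $\eta(x)\le\alpha^2$. Then $v(x)$ is close to $v_+$, so $v^h(x)>2v_+$ for some $h\in(0,1]$. As $v\le\frac32v_++C\nu$, it follows that $h^{-1}\int_x^{x+h}\nu>c$. If also $\pi(x)>\tau$, then (3.10) gives $(\nu\mathbf 1_{\{\pi>\tau/2\}})^*(x)>c$. The set of such points $x$ therefore has measure at most $C\int_{\{\pi>\tau/2\}}\nu$. Integrating in $\tau$ and adding the set $\{\eta>\alpha^2\}$, we get

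$$
\int_\Omega\pi\le C_\alpha N.\tag{3.11}
$$

Integration of (3.5) over $\mathbb R$ and (3.9) give $I\lesssim\delta^2\alpha^{-2}\int\pi$. Also $\int\pi\le1+\int_\Omega\pi\le1+C_\alpha I$. These two inequalities prove the first and third bounds in (3.6). The second follows from $\pi(x)=-\int_x^\infty\pi_x\lesssim(\delta/\alpha)\int\pi$.

The first bound in (3.7) is (3.10) with $x'=x+1$. For the second, write

$$
W^2(x)-1=2\int_x^{x+1}\nu(x')\exp\Big(2\int_x^{x'}\nu\Big)dx'.
$$

By (3.10) and Fubini's theorem,

$$
\int\pi(1+\nu)(W^2-1)\le4\int(\pi\nu)(x')\int_{x'-1}^{x'}(1+\nu(x))\exp\Big(-\int_x^{x'}\nu\Big)dx\,dx'\le8N.
$$

Together with (3.11) and $1+\eta\le2(1+\nu)$, this proves (3.7).

Finally, $\pi-k(y)$ vanishes at infinity and

$$
\varepsilon(\pi-k(y))_x=\pi P+\varepsilon(1-g)\pi k'.\tag{3.12}
$$

The $L^1$ norm of the right side is at most $C_\alpha(I+\delta\sqrt I)\le C_\alpha\delta\sqrt I$. This gives (3.8). ∎

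We now compare $\mathcal F$ with the usual relative entropy.

**Lemma 3.3.** *Let $x_0$ be the point where $y(x_0)=\frac12$. Then*

$$
\mathcal F(U)\lesssim\int\eta(U|U^S),\qquad \int\eta\big(U|U^S(\cdot-x_0)\big)\le C_\alpha\mathcal F(U),\tag{3.13}
$$

$$
\|y-Y(\cdot-x_0)\|_\infty\le C_\alpha\delta^{-1}\sqrt I.\tag{3.14}
$$

*Proof.* On $\{L>1\}$ the maximal function of $\eta(U|U^S)$ exceeds a positive constant. Hence $h:=\int(1-g)\lesssim\int\eta(U|U^S)$. Take $\hat y(x)=Y(\int_0^xg)$ as a competitor. Since $\hat y_x=gk(\hat y)$, the second integrand in (3.3) equals $(1-g)k(\hat y)$. Moreover,

$$
\|\hat y-Y\|^2\le\int\big(Y(x+h)-Y(x-h)\big)=2h.
$$

With (2.5), this proves the first inequality.

Next put $f=y_x-k(y)$ and $\Delta=y-Y_0$, where $Y_0=Y(\cdot-x_0)$. Then $\Delta(x_0)=0$ and

$$
\Delta_x=\frac{k(y)-k(Y_0)}{y-Y_0}\Delta+f.
$$

For $x>x_0$ we have $y>\frac12$. By concavity of $k$, the quotient is at most $(k(Y_0)-k(\frac12))/(Y_0-\frac12)$. This is always at most $C\delta$, and it is at most $-c\delta$ once $x-x_0\ge C/\delta$. The case $x<x_0$ is symmetric. Hence

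$$
|\Delta(x)|\lesssim\int \exp(-c\delta|x-x'|)\,|f(x')|\,dx'.
$$

By (3.6), $f^2\le2(y_x+k)H\le C_\alpha\delta H$. Thus $\delta^2\|\Delta\|^2\lesssim\|f\|^2\le C_\alpha\mathcal F$, and (2.5) completes the proof of (3.13). For (3.14), write $f=(\pi-k)-(1-g)\pi$ and use (3.8) and (3.11). ∎

## 4. Basic energy estimates

Let $(U,z)$ be a strong solution on $[0,T]$, and write $\mathcal F(t)=\mathcal F(U(t))$. Given a minimizer $y$ at time $t$, define the relative dissipation by

$$
w=u_x-\frac\theta{\bar\theta}\bar u_x,\qquad \mathfrak d=\omega\bar\theta\Big(\frac{\mu w^2}{v\theta}+\frac{\kappa\ell_x^2}{v}\Big),\qquad D=\int\mathfrak d,\qquad \mathcal D=D+\delta I+N.
$$

The goal of this section is the following.

**Proposition 4.1.** *There are $\alpha,\delta_0,c>0$, independent of the solution, such that for $\delta\le\delta_0$ the function $\mathcal F$ is absolutely continuous and*

$$
V(t):=-\frac d{dt}\Big(\mathcal F+2\lambda\int z\Big)\ge c\,(D+\delta I)\tag{4.1}
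$$

*for almost every $t$ and every minimizer at time $t$.*

Let $\Psi=\vartheta(\psi,\ell)(\mu_1\psi+\mu_2\ell)$. Here $\vartheta$ is a smooth cut-off, equal to one for $|\psi|+|\ell|\le1$ and to zero for $|\psi|+|\ell|\ge2$. Since $\psi_x=w+\chi\bar u_x/\bar\theta$,

$$
|\psi_x|+|\ell_x|\lesssim\sqrt{v\mathfrak d}+\delta\pi\varrho\qquad\text{where }|\ell|\le2.\tag{4.2}
$$

**Lemma 4.1.** *The function $\mathcal F$ is absolutely continuous. For almost every $t$ and every minimizer,*

$$
\frac d{dt}\Big(\mathcal F+2\lambda\int z\Big)\le-D+\int\pi Q+\varepsilon\int g\pi L_t,\tag{4.3}
$$

*where*

$$
Q=g\Xi-\sigma P-\sigma\varepsilon(1-g)k'+\omega\Psi\Big(\frac P\varepsilon+k'\Big)+(\omega\Psi)_x,
$$

*and $\Xi=\Xi_1+\Xi_2$ with*

$$
\begin{aligned}
\Xi_1&=\alpha(p-\bar p)\psi-\omega\big[\bar u'(p-\bar p)+\bar p'\psi\big],\\
\Xi_2&=-\alpha\Big[\frac{\mu\psi u_x}v+\frac{\kappa\chi\theta_x}{v\theta}\Big]-\omega\Big[\frac{\mu\bar u'w}v+\frac{\kappa\bar\theta'\ell_x}v\Big].
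\end{aligned}
$$

*Proof.* In this paragraph, bounds may depend on the solution and on $T$. The function $L-1$ is supported in a fixed interval, and $|L_t|\le C\|u_x\|_\infty$. All minimizers at all times have $\|y-Y\|$ bounded. For such $y$,

$$
|J(U(t),y)-J(U(t_0),y)|\le C\int_{t_0}^t\big(\|U_t\|+\|u_x\|_\infty\big)d\tau.
$$

Hence $\mathcal F$ is absolutely continuous. At almost every $t$, the function $\mathcal F$ is differentiable, $U-U^S$ and $L-1$ are differentiable in $L^2$, and $v$ is differentiable in $L^\infty$. If $y$ is a minimizer at such a time, then $J(U(\cdot),y)$ touches $\mathcal F$ from above. Therefore

$$
\dot{\mathcal F}=\int\omega\,\eta_t+\varepsilon\int g\pi L_t,
$$

where $y$ is held fixed in $\eta_t$.

From $e_t=\theta s_t-pu_x$ and $\theta s_t=\mu u_x^2/v+(\kappa\theta_x/v)_x+\lambda\phi z$ we get

$$
\eta_t=-\big((p-\bar p)\psi\big)_x-(p-\bar p)\bar u_x-\psi\bar p_x+\psi\Big(\frac{\mu u_x}v\Big)_x+\frac\chi\theta\Big[\frac{\mu u_x^2}v+\Big(\frac{\kappa\theta_x}v\Big)_x+\lambda\phi z\Big].
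$$

Multiply by $\omega$ and integrate by parts, using

$$
\omega_x=\alpha g\pi,\qquad \chi u_x-\theta\psi_x=-\bar\theta w,\qquad \Big(\frac\chi\theta\Big)_x=\frac{\bar\theta}\theta\ell_x,\qquad \frac{\theta_x}\theta=\ell_x+\frac{\bar\theta_x}{\bar\theta}.
$$

The result is

$$
\int\omega\eta_t=-D+\int g\pi\Xi+\lambda\int\omega\frac\chi\theta\phi z.
$$

Since $\omega\chi/\theta\le2$, the last term is handled by (2.7). To obtain (4.3), add the two vanishing integrals $-\sigma\varepsilon\int(\pi-k(y))_x$ and $\int(\pi\omega\Psi)_x$, expanded by (3.12) and (3.5). ∎

The Euler–Lagrange equation also controls higher moments of the perturbation.

**Lemma 4.2.** *We have*

$$
\alpha\int\pi\varrho\eta\lesssim D+\delta I,\qquad \int_\Omega\pi\varrho(1+\eta)\le C_\alpha\delta^{1/4}\mathcal D.\tag{4.4}
$$

*Proof.* Let $C_1\delta/\alpha\le\tau\le\frac12$ and $f=(\varrho-\tau)_+$. If $C_1$ is large, (2.4) and (3.9) give $P+\varepsilon k'\ge\alpha\eta/2$ on $\{f>0\}$. On that set we also have $v\lesssim\eta/\tau^2$ and $\varrho\lesssim\eta/\tau$. Multiply (3.5) by $f$, integrate by parts, and use (4.2):

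$$
\frac\alpha2\int\pi\eta f\le\varepsilon\int\pi|f_x|\lesssim\frac\delta\tau\big(\|\pi\|_\infty ID\big)^{1/2}+\frac{\delta^2}\tau\|\pi\|_\infty I.
$$

By (3.6),

$$
\alpha\int_{\{\varrho>2\tau\}}\pi\varrho\eta\lesssim\frac{\delta}{\tau\sqrt\alpha}(D+\delta I).
$$

For the first inequality, take $\tau=C_1\delta/\alpha$. The set $\{\varrho\le2\tau\}$ then contributes at most $2C_1\delta I$.

For the second, take $\tau=\delta^{1/4}$. By (3.7), the set $\Omega\cap\{\varrho\le2\tau\}$ contributes at most $C_\alpha\tau N$. On $\{\varrho>2\tau\}$ we have $1+\eta\lesssim\eta/\tau^2$, so this set contributes at most $C_\alpha\delta\tau^{-3}\mathcal D$. ∎

The maximal function was included in $L$ to obtain the following pointwise bounds. Put $M(x)=(1+D)W(x)$. Since $N\le1$, (3.7) gives

$$
\int_\Omega\pi M(1+\eta)\le C_\alpha(1+D)N\le C_\alpha\mathcal D.\tag{4.5}
$$

**Lemma 4.3.** *For almost every $t$ and $x$,*

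$$
(1+\theta)^{b+1}\lesssim LM,\qquad g|L_t|\lesssim\big(M+\sqrt{M\mathfrak d^*}\big)\mathbf 1_\Omega.\tag{4.6}
$$

*Consequently, $\varepsilon\int g\pi|L_t|\le C_\alpha\delta\,\mathcal D$.*

*Proof.* For the first bound, we may assume that $\theta(x)$ is large. Put

$$
h=\min\Big\{\frac12,\ \frac{c_1\theta(x)^b}{L(x)(1+D)}\Big\}.
$$

Suppose $x<x'\le x+h$ and $|\ell-\ell(x)|\le1$ on $[x,x']$. Then $v/\kappa\lesssim(1+v)\theta(x)^{-b}$ on this interval, and (3.2) gives

$$
|\ell(x')-\ell(x)|^2\lesssim D\int_x^{x'}\frac v\kappa\lesssim DL(x)h\,\theta(x)^{-b}\le c_1.
$$

For small $c_1$, continuity shows that $|\ell-\ell(x)|\le1$ on all of $[x,x+h]$. There $\nu\gtrsim\theta(x)$, so $h\theta(x)\lesssim\mathcal E(x)$. Thus either $\theta\lesssim\mathcal E$ or $\theta^{b+1}\lesssim L(1+D)\mathcal E$ at $x$. Both cases imply the first bound.

Where $L$ is differentiable in $t$, its derivative equals that of any function attaining the maximum that defines $L$. In particular, $L_t=0$ where $L=1$. We use

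$$
|u_x|\lesssim\sqrt{v\theta\mathfrak d}+\theta.
$$

If the maximum is attained by $v_+/(2v)$ or at $h=0$, then $|L_t|\lesssim L^2|u_x|$. The claim follows from (3.2), the first bound, and $\mathfrak d\le\mathfrak d^*$.

If the maximum is attained at some $h>0$, then

$$
2v_+L_t=\int_0^1\Lambda(\tau)u_x(x+h\tau)\,d\tau=-\frac1h\int_0^1\Lambda'(\tau)\big(u(x+h\tau)-u_+\big)d\tau.
$$

As $|u-u_+|\lesssim1+\sqrt\nu$, the last expression is $O\big(h^{-1}(1+\sqrt{\mathcal E/h})\big)$. There are three cases.

- If $h\ge\frac12$, this bound is $O(W)$.
- If $h<\frac12$ and $hL(x)\int_x^{x+h}\mathfrak d>1$, then $h^{-1}\le LD$ and $h^{-2}\le L\mathfrak d^*$. Hence $|L_t|\lesssim L\sqrt{M\mathfrak d^*}$.
- If $h<\frac12$ and $hL(x)\int_x^{x+h}\mathfrak d\le1$, then (3.2) bounds the oscillation of $\ell$ on $[x,x+h]$. So $\theta\lesssim\theta(x)$ there, and the first expression for $L_t$ gives $|L_t|\lesssim\sqrt{L\theta\mathfrak d^*}+\theta$ at $x$.

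The factor $g$ absorbs all powers of $L$, which proves (4.6). Finally, (2.6) and (3.7) give

$$
\int_\Omega\pi\sqrt{M\mathfrak d^*}\le C_\alpha\big((1+D)ND\big)^{1/2}\le C_\alpha\mathcal D.
$$

Together with (4.5), this proves the last assertion. ∎

We can now estimate $Q$ on the exceptional set $\Omega$.

**Lemma 4.4.** *We have* $\displaystyle\int_\Omega\pi Q\le-\sigma\alpha\int_\Omega\pi\eta+C_\alpha\delta^{1/8}\mathcal D.$

*Proof.* By (2.4) and (3.2), $1+p\lesssim L(1+\eta)$. By (1.4), $\sqrt{1+p}\lesssim\sqrt L(1+\theta)^{b+1}$. If $\varrho<1$, then $\theta\lesssim1$ and $|(p-\bar p)\psi|\lesssim L\varrho$. If $\varrho=1$, we use

$$
|(p-\bar p)\psi|\lesssim\sqrt{1+p}\,(1+p+\psi^2)\lesssim L^3M(1+\eta).
$$

In both cases, $g|\Xi_1|\lesssim(\varrho+\delta)M(1+\eta)$.

Expressing $u_x$ and $\theta_x$ through $w$ and $\ell_x$, we find $|\Xi_2|\lesssim\sqrt{S\mathfrak d}+\delta S$, where

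$$
S=\frac{(1+\psi^2)\theta+(1+\theta)^2\kappa}{v}\lesssim L(1+\theta)^{b+1}(1+\eta)\lesssim L^2M(1+\eta).
$$

Also $|\Psi|\lesssim\delta\varrho$, and $|(\omega\Psi)_x|\lesssim\delta(1+\sqrt{v\mathfrak d})$ by (4.2). With (3.4), these bounds yield

$$
Q\le-\sigma\alpha\eta+C(\varrho+\delta)M(1+\eta)+C\sqrt{M(1+\eta)\mathfrak d}.
$$

Multiply by $\pi$ and integrate over $\Omega$. By (4.5), the term with the factor $\delta$ contributes at most $C_\alpha\delta\mathcal D$. The square root contributes at most $C_\alpha(\|\pi\|_\infty D\mathcal D)^{1/2}\le C_\alpha\sqrt\delta\,\mathcal D$. For the remaining term, (3.6), (3.7) and (4.4) give

$$
\int_\Omega\pi\varrho M(1+\eta)\le C_\alpha DN+\Big(\int_\Omega\pi\varrho(1+\eta)\Big)^{1/2}\Big(\int_\Omega\pi(1+\eta)W^2\Big)^{1/2}\le C_\alpha\delta^{1/8}\mathcal D.\qquad∎
$$

The value of $\varepsilon$ in (3.1) is chosen for the next lemma.

**Lemma 4.5.** *If $\alpha$ is small, then*

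$$
\int_{\mathbb R\setminus\Omega}\pi Q\le-c\delta\int_{\mathbb R\setminus\Omega}\pi\eta+C\sqrt\alpha\,(D+\delta I)+C_\alpha\delta^2I.
$$

*Proof.* Outside $\Omega$ we have $g=1$ and $\Psi=\mu_1\psi+\mu_2\ell$. Put

$$
r=|(\varphi,\psi,\xi)|\sim\sqrt\eta\le\alpha,\qquad \Psi_1=\mu_1'\psi+(\mu_2'+\mu_1\bar u')\ell=O(\delta^2r).
$$

*Step 1: the linear terms.* We have $\chi/\bar\theta=\ell+O(r^2)$, $w=\psi_x-\pi\bar u'\ell+O(\delta\pi r^2)$, and $\alpha\pi\lesssim\delta$. Hence

$$
\Xi_2=-\alpha\pi\Psi-\omega(\mu_1\psi_x+\mu_2\ell_x)+\omega\pi\mu_1\bar u'\ell+O(\alpha r\sqrt{\mathfrak d}+\delta^2r^2).
$$

It follows that

$$
\Xi_2+(\omega\Psi)_x=\omega\pi\Psi_1+O(\alpha r\sqrt{\mathfrak d}+\delta^2r^2).\tag{4.7}
$$

In this step, derivatives of $\tilde p$ and $\tilde\theta$ are evaluated at $(\bar v,\bar s)$. Put $p_{\rm rel}=p-\bar p-\tilde p_v\varphi-\tilde p_s\xi$. The Maxwell relation $\tilde\theta_v=-\tilde p_s$ gives

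$$
\bar p'\varphi-\bar\theta'\xi=\bar v'(\tilde p_v\varphi+\tilde p_s\xi)-\bar s'(\tilde\theta_v\varphi+\tilde\theta_s\xi),
$$

and $\tilde\theta_v\varphi+\tilde\theta_s\xi=\bar\theta\ell+O(r^2)$. Using $\sigma\bar v'=-\bar u'$, we obtain

$$
\Xi_1-\sigma P=\alpha\big[(p-\bar p)\psi-\sigma\eta\big]-\omega\bar u'p_{\rm rel}-\omega\big[(\bar p'-\sigma\bar u')\psi-\sigma\bar\theta\bar s'\ell\big]+O(\delta^2r^2).
$$

By (2.2), the last bracket equals $k'\Psi+k\Psi_1$. Combining this with (4.7),

$$
Q=Q_1+Q_2+Q_3+\omega(\pi-k)\Psi_1+O(\alpha r\sqrt{\mathfrak d}+\delta^2r^2),\tag{4.8}
$$

where

$$
Q_1=\alpha\big[(p-\bar p)\psi-\sigma\eta\big],\qquad Q_2=-\omega\bar u'p_{\rm rel},\qquad Q_3=\frac{\omega\Psi P}{\varepsilon}.
$$

By (3.6) and (3.8), the other terms in (4.8) contribute to the integral at most

$$
C_\alpha\delta^2I+C\alpha\big(\|\pi\|_\infty ID\big)^{1/2}\le C_\alpha\delta^2I+C\sqrt\alpha\,(D+\delta I).
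$$

*Step 2: the quadratic and cubic terms.* Put

$$
\zeta=|\psi+\sigma_0\varphi|+|\xi|,\qquad \mathcal R=r(\zeta+\alpha r)(\alpha r+\delta).
$$

Regard $(p-\bar p)\psi-\sigma\eta$ as a function of $(\varphi,\psi,\xi)$. Replacing the parameters $(\bar v,\bar s,\sigma)$ by $(v_+,s_+,\sigma_0)$ changes it by $O(\delta r^2)$. Its quadratic part is then

$$
-\frac{\sigma_0}2\Big(\psi+\sigma_0\varphi-\frac{\tilde p_s}{\sigma_0}\xi\Big)^2-\frac{\sigma_0^2\tilde\theta_s-\tilde p_s^2}{2\sigma_0}\,\xi^2\le-c\zeta^2,
$$

because $\sigma_0^2\tilde\theta_s-\tilde p_s^2=-\theta p_v/e_\theta>0$ at $U_+$. On the line $\zeta=0$, its cubic part is

$$
\tfrac12\tilde p_{vv}\varphi^2\psi+\tfrac16\sigma_0\tilde p_{vv}\varphi^3=-\tfrac13\gamma_0\varphi^3.
$$

Therefore, recalling that $\bar u'=-\sigma\delta$,

$$
Q_1\le-c\alpha\zeta^2-\frac{\gamma_0}3\alpha\varphi^3+C\mathcal R,\qquad Q_2=\frac{\gamma_0}2\delta\varphi^2+O(\mathcal R).
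$$

Next, $\ell=-(p_\theta/e_\theta)(U_+)\varphi+O(\zeta+\alpha r)$. So (2.3) and (3.4) give

$$
\omega\Psi=\delta\big(\mu_0\varphi+O(\zeta+\alpha r)\big),\qquad P=\sigma_0^2(\alpha\varphi^2-2\delta\varphi)+O\big((\zeta+\alpha r)(\alpha r+\delta)\big).
$$

By (3.1),

$$
Q_3=\frac{\gamma_0}3\alpha\varphi^3-\frac{2\gamma_0}3\delta\varphi^2+O(\mathcal R).
$$

The cubic terms cancel, and the damping in $Q_3$ exceeds the compression term $Q_2$:

$$
Q_1+Q_2+Q_3\le-c\alpha\zeta^2-\frac{\gamma_0}6\delta\varphi^2+C\mathcal R.
$$

Since $r\lesssim\alpha$ and $\delta\le\alpha^2$, Young's inequality gives $C\mathcal R\le\frac c2\alpha\zeta^2+C(\alpha^2r^3+\alpha\delta r^2)$. Also $r^2\lesssim\varphi^2+\zeta^2$ and $r^3\lesssim|\psi|^3+\zeta^3\lesssim\varrho\eta+\alpha\zeta^2$. For small $\alpha$ we conclude that

$$
Q_1+Q_2+Q_3\le-c\delta\eta+C\alpha^2\varrho\eta.
$$

The first inequality in (4.4) finishes the proof. ∎

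*Proof of Proposition 4.1.* Insert Lemmas 4.3–4.5 into (4.3). This gives

$$
-V\le-D-c\delta I-c\alpha N+C\sqrt\alpha\,(D+\delta I)+C_\alpha\delta^{1/8}(D+\delta I+N).
$$

Choose first $\alpha$ and then $\delta_0$ sufficiently small. ∎

The parameter $\alpha$ is now fixed. For each $t>0$ choose a minimizer, and let $x_0(t)$ be as in Lemma 3.3. Set $X_0(t)=x_0(t)-\sigma t$ and $X_0(0)=0$.

**Lemma 4.6.** *For $0\le t_0\le t\le T$,*

$$
\mathcal F(t)+\int\eta\big(U(t)|U^S(\cdot-\sigma t-X_0(t))\big)+\int_0^tV\,d\tau\lesssim E_0,\tag{4.9}
$$

$$
|X_0(t)-X_0(t_0)|\le C_\delta\Big(E_0+\sqrt{E_0(1+t-t_0)}\Big).\tag{4.10}
$$

*Proof.* Estimate (4.9) follows from (4.1) and (3.13). For a compactly supported Lipschitz function $f$, the mass equation gives

$$
\int f(x-\sigma\tau)v(\tau,x)\,dx\,\Big|_{\tau=t_0}^{\tau=t}=-\int_{t_0}^t\!\!\int f'(x-\sigma\tau)\,(u+\sigma v-u_+-\sigma v_+)\,dx\,d\tau.\tag{4.11}
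$$

The last factor vanishes on every translate of $U^S$.

Put $\Delta=|X_0(t)-X_0(t_0)|$ and $h=\Delta+t-t_0+\delta^{-1}$. Choose $0\le f\le1$ with $|f'|\le1/h$, equal to one within distance $2h$ of $X_0(t_0)$ and to zero beyond distance $3h$. By (2.4) and (4.9), the right side of (4.11) is $O(E_0+\sqrt{E_0h})$. So is the error made by replacing $v$ on the left by the shifted profiles.

After this replacement, the left side has modulus at least $c\delta\Delta$, because $v^S$ is increasing and $Y(1/\delta)-Y(-1/\delta)\ge c$. Thus $\delta\Delta\lesssim E_0+\sqrt{E_0h}$, which implies (4.10). ∎

## 5. Uniform bounds for the specific volume

From now on, constants may depend on $\delta$ and the data, but not on $T$. We put $V=\infty$ on the null set excluded in Proposition 4.1. By (4.1) and (4.9),

$$
\int\eta\le C,\qquad D+I\le CV,\qquad \int_0^TV\,dt\le C.
$$

From (4.2) and (2.4),

$$
\|\varrho\|_\infty^2\le2\int\varrho|\varrho_x|\le C(\sqrt V+V).\tag{5.1}
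$$

Call a time *good* if $V(t)\le c_2$, where $c_2$ is so small that (5.1) gives $\|\varrho\|_\infty\le\delta$. The other times have total measure at most $C$. At good times $|\theta-\theta_+|\le C_*\delta$, with $C_*$ independent of the data and of $\delta$.

Let $\Theta(t)=1+\|\theta(t)\|_\infty$. For $n>0$, integrating $|\partial_x\exp(n\ell/2)|$ over $\{\ell>1\}$ gives

$$
\Theta^n\le C\Big(1+V\int_{\{\ell>1\}}\frac{v\theta^n}\kappa\Big).\tag{5.2}
$$

In particular, $\Theta\le C(1+V\|v\|_\infty)$ and $a\Theta^4\le C(1+V)$.

The next proof uses the representation of $v$ due to Kazhikhov and Shelukhin [13], localized as in Jiang [5].

**Lemma 5.1.** *We have $C^{-1}\le v\le C$ on $[0,T]\times\mathbb R$.*

*Proof.* Let $\langle\cdot\rangle$ be the mean over an interval of length $h$ containing $x$. By (2.4), we can fix $h$ so large that $v_+/2\le\langle v\rangle\le2v_+$ for all such intervals and all times. Moreover, $\langle|u|+|\ln v|+vp\rangle\le C$.

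The stress $\Sigma=\mu u_x/v-p$ satisfies $\Sigma_x=u_t$ and $\Sigma=\mu(\ln v)_t-p$. Hence

$$
\int_{t_0}^t\Sigma(\tau,x)\,d\tau=-\int_{t_0}^t\langle p\rangle\,d\tau+O(1).\tag{5.3}
$$

At good times, Jensen's inequality gives $a\theta^4/3-\langle p\rangle\le-R\theta_+/(4v_+)$. This requires one last decrease of $\delta_0$, which is independent of the data. At the other times, $a\theta^4/3-\langle p\rangle\le C(1+V)$. Therefore

$$
\int_{t_0}^t\Big(\Sigma+\frac a3\theta^4\Big)d\tau\le C-c(t-t_0).
$$

Solving $\mu v_t=(\Sigma+a\theta^4/3)v+R\theta$, we obtain

$$
\|v(t)\|_\infty\le C+C\int_0^t\exp(-c(t-\tau))\,\Theta\,d\tau\le C+C\int_0^tV\|v\|_\infty\,d\tau.
$$

Gronwall's inequality gives the upper bound.

Next solve $\mu v_t=\Sigma v+vp$ from time $t_0$ and take the mean. By (5.3),

$$
\frac{v_+}2\le C\exp\Big(-\frac1\mu\int_{t_0}^t\langle p\rangle\,d\tau\Big)+C(t-t_0).
$$

This bounds $\int_{t_0}^t\langle p\rangle\,d\tau$ when $t-t_0$ is small. Hence $\int_{t_0}^t\langle p\rangle\,d\tau\le C(1+t-t_0)$ in general.

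Suppose that $v(\cdot,x)\le\underline v$ on $[t_0,t]$. Then $p(\cdot,x)\ge c/\underline v$ at the good times of this interval, so

$$
\mu\ln\frac{v(t,x)}{v(t_0,x)}=\int_{t_0}^t(\Sigma+p)\,d\tau\ge-C(1+t-t_0)+\frac c{\underline v}(t-t_0-C)_+.
$$

Fix $\underline v<\inf v_0$ so small that the right side is bounded below. If $v(t,x)<\underline v$, take for $t_0$ the last earlier time at which $v(\cdot,x)=\underline v$. This gives the lower bound. ∎

## 6. Uniform bounds for the absolute temperature

Let $\mathcal A=\{x:\theta>2\theta_+\}$. This set is empty at good times, and $\int_{\mathcal A}\theta^m\le C$. Lemma 5.1, (5.2) and the definition of $D$ give

$$
\Theta^{b+m}+\|p-\bar p\|^2+\int(1+\theta)^b\frac{\theta_x^2}{\theta^2}\le C(1+V),\qquad \int_{\mathcal A}\frac{\theta_x^2}{\theta^2}\le CV.\tag{6.1}
$$

On an interval $[t_0,t_0+1]$, the relative entropy with respect to the fixed profile $U^\sharp=U^S(\cdot-\sigma t_0-X_0(t_0))$ is bounded, by (4.9), (4.10) and (2.5). Multiplying the momentum equation by $u-u^\sharp$ gives

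$$
\frac d{dt}\|u-u^\sharp\|^2+c\|u_x\|^2\le C\big(1+\|p-p^\sharp\|^2\big)\le C(1+V).
$$

Hence $V_1:=1+V+\|u_x\|^2$ has uniformly bounded integrals over time intervals of length at most one.

We write the temperature equation as

$$
e_\theta\theta_t-q_x=f,\qquad q=\frac{\kappa\theta_x}v,\qquad f=\frac{\mu u_x^2}v-\theta p_\theta u_x+\lambda\phi z.\tag{6.2}
$$

**Lemma 6.1.** *For $0\le t\le T$,*

$$
\|v_x(t)\|^2+\|u_x(t)\|^2+\int_{(t-1)_+}^t\|u_{xx}\|^2d\tau\le C.
$$

*Proof.* Put $\mathcal G^2=\int(1+\theta)^{2b+m-1}\theta_x^2$.

*Step 1: the volume gradient.* We use a variant of Kanel's variable [6]. Let $\hat u(x)=\int_x^{x+1}u$. Then $\|u-\hat u\|\le C$ and $\|\hat u_t\|^2=\|\Sigma(\cdot+1)-\Sigma\|^2\le CV_1$. The function $\mathcal N=\mu v_x/v-(u-\hat u)$ satisfies

$$
\mathcal N_t+\frac{R\theta}{\mu v}\mathcal N=-\frac{R\theta}{\mu v}(u-\hat u)+\hat u_t+\frac43a\theta^3\theta_x+\frac Rv\theta_x.
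$$

If $a>0$, then $8-b\le b+4$, so (6.1) gives $\|\theta^3\theta_x\|\le C(1+V)$. Thus the right side has $L^2$ norm at most $CV_1$, apart from the term $R\theta_x\mathbf 1_{\mathcal A}/v$. For that term we use Young's inequality with the weight $\theta$, together with $\int_{\mathcal A}\theta_x^2/\theta\le C\sqrt V\mathcal G$.

At all times $\theta\ge c-CV$. So $n=1+\|\mathcal N\|^2\sim1+\|v_x\|^2$ obeys

$$
\dot n+cn\le C\big(V_1\sqrt n+Vn+\sqrt V\mathcal G\big).\tag{6.3}
$$

*Step 2: a moment of the temperature.* We use a truncated multiplier, as in [14]. Let

$$
j(\theta)=\big(\theta^{b+m}-(2\theta_+)^{b+m}\big)_+,\qquad B(v,\theta)=\int_0^\theta e_\theta(v,\theta')j(\theta')\,d\theta'.
$$

Then $1+\int B\sim1+\int_{\mathcal A}\theta^{b+2m}$ and $|B_v|\le C\theta^{b+2m}\mathbf 1_{\mathcal A}$. Multiply (6.2) by $j(\theta)$. Using (6.1) and $\beta\le b+2m$, we get

$$
\frac d{dt}\int B+c\mathcal G^2\le C(1+V)+C\Theta^{b+m}\Big(\|u_x\|^2+\int_{\mathcal A}(\theta^{2m}+\theta^\beta)\Big)\le CV_1\Big(1+\|u_x\|^2+\int B\Big).
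$$

Next multiply the momentum equation by $-u_{xx}$. Since $2m-2\le2b+m-1$,

$$
\frac d{dt}\|u_x\|^2+c\|u_{xx}\|^2\le C\big(\mathcal G^2+\Theta^2n+\|u_x\|\,\|u_{xx}\|\,n\big).
$$

Here $\Theta^2\le C+C\int_{\mathcal A}\theta|\theta_x|\le C(1+\sqrt\Theta\,\mathcal G)$, so $\Theta^2n\le C(\mathcal G^2+V_1n^2)$. For a large constant $C_2$, the function $\mathcal H=1+\|u_x\|^2+C_2\int B$ therefore satisfies

$$
\dot{\mathcal H}+c\big(\mathcal G^2+\|u_{xx}\|^2\big)\le CV_1(\mathcal H+n^2).
$$

Every unit interval contains a time at which $V_1\le C$, and hence $\mathcal H\le C$. Apply Gronwall's inequality from such a time in $[t-2,t-1]$, or from $0$ if $t<2$. With $\bar n(t)=\max_{[0,t]}n$, we obtain

$$
\mathcal H(t)+\int_{(t-1)_+}^t\big(\mathcal G^2+\|u_{xx}\|^2\big)d\tau\le C\bar n(t)^2.\tag{6.4}
$$

*Step 3: closing the estimates.* Integrate (6.3) from $t_0$ with the factor $\exp(-c(t-\tau))$, and use (6.4):

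$$
n(t)\le n(t_0)+C\sqrt{\bar n(t)}+C\bar n(t)\Big[\int_{t_0}^tV\,d\tau+\Big(\int_{t_0}^tV\,d\tau\Big)^{1/2}\Big].
$$

Divide $[0,T]$ into intervals on each of which $\int V\,d\tau$ is so small that the last term is at most $\bar n(t)/2$. Their number is bounded independently of $T$. Induction over these intervals gives $\bar n(T)\le C$, and (6.4) completes the proof. ∎

**Lemma 6.2.** *For $0\le t\le T$, we have $C^{-1}\le\theta\le C$, $z\le\exp(-ct)$, and*

$$
\|\theta_x(t)\|^2+\|z_x(t)\|^2+\int_{(t-1)_+}^t\|U_t\|^2d\tau\le C.
$$

*Proof.* Since $p_\theta\le Ce_\theta$ and $\beta\le b+2m$,

$$
-C\|u_x\|_\infty\,\theta\le\frac f{e_\theta}\le C\big(\|u_x\|_\infty^2+\Theta^{b+m}\big)\Theta.
$$

The maximum principle for (6.2) gives

$$
\begin{aligned}
\Theta(t)&\le\Theta(t_0)\exp\Big(C\int_{t_0}^t\big(\|u_x\|_\infty^2+\Theta^{b+m}\big)d\tau\Big),\\
\inf\theta(t)&\ge\inf\theta(t_0)\exp\Big(-C\int_{t_0}^t\|u_x\|_\infty\,d\tau\Big).
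\end{aligned}
$$

We can choose $t_0\in[t-C,t]$ that is either zero or a good time. Then (6.1) and Lemma 6.1 give both bounds on $\theta$. In particular $\phi\ge c$, so $\|z\|_\infty\le\exp(-ct)$ and $\|z\|_1\le C\exp(-ct)$.

Next multiply (6.2) by $\kappa\theta_t/v$, in the spirit of [12], and use

$$
\Big(\frac{\kappa\theta_t}v\Big)_x=q_t-\frac{\kappa_1}{v^2}(v_x\theta_t-u_x\theta_x),\qquad \|q\|_\infty^2\le C\|q\|\big(\|\theta_t\|+\|f\|\big).
$$

By Lemma 6.1 and Young's inequality,

$$
\frac d{dt}\|q\|^2+c\|\theta_t\|^2\le C\big(\|q\|^2+\|f\|^2\big)\le C\big(1+V+\|u_{xx}\|^2\big).
$$

Since $\|q\|^2\le C(1+V)$, integration from zero or from a nearby good time bounds $\|\theta_x\|$ and the integral of $\|\theta_t\|^2$. The bounds on $v_t$ and $u_t$ then follow from (1.1).

Finally, testing the equation for $z$ with $z$ gives $\int_0^T\|z_x\|^2dt\le C$. Testing it with $-z_{xx}$ gives $\frac d{dt}\|z_x\|^2\le C(\|z_x\|^2+\|z\|^2)$. Hence $\|z_x\|\le C$. ∎

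## 7. Proof of the main results

By Lemmas 4.6, 5.1, 6.1 and 6.2, the norm $\|(U-U^S,z)\|_{H^1}$ stays bounded on bounded time intervals, and $v,\theta$ stay away from zero. The local solution is therefore global and satisfies (1.6). Theorem 1.2 is Lemma 4.6 with $t_0=0$. It remains to prove (1.7) for $U$.

*Step 1: convergence to the family of translates.* Lemmas 6.1 and 6.2 give $\|U(t)-U(t_0)\|_\infty\le C|t-t_0|^{1/4}$ for $|t-t_0|\le1$. They also show that $U$ is uniformly Hölder continuous in $x$. We claim that

$$
\inf_{h\in\mathbb R}\|U(t)-U^S(\cdot-h)\|_\infty\to0\quad\text{as }t\to\infty.\tag{7.1}
$$

Since $V$ is integrable, it suffices to prove that $\|U(t_i)-U^S(\cdot-x_0(t_i))\|_\infty\to0$ whenever $t_i\to\infty$ and $V(t_i)\to0$. For $u$ and $\theta$ this follows from (5.1) and (3.14). For $v$, consider any sequence of points $x_i$. After passing to a subsequence, there are two cases.

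Suppose first that $x_i-x_0(t_i)$ is bounded. By (3.8) and (3.14), $\pi\ge c$ on $[x_i-1,x_i+1]$ for large $i$. Since $I\to0$, the function $v(t_i)-v^S(\cdot-x_0(t_i))$ tends to zero in $L^2$ on this interval. By equicontinuity, it tends to zero at $x_i$.

Suppose next that $x_i-x_0(t_i)\to\pm\infty$. A subsequence of $U(t_i+\cdot,x_i+\cdot)$ converges locally uniformly on $[0,1]\times\mathbb R$ to some $U^\infty$. We have $V(t_i+\cdot)\to0$ in $L^1(0,1)$, and $x_0(t_i+\cdot)-x_0(t_i)$ is bounded by (4.10). Hence (5.1), (3.14) and (4.9) give

$$
(u^\infty,\theta^\infty)=(u_\pm,\theta_\pm),\qquad v^\infty(t)-v_\pm\in L^2.
$$

Pass to the limit in $v_t=u_x$ and $u_t+p_x=\mu(\ln v)_{tx}$. We find that $p(v^\infty,\theta_\pm)$ does not depend on $x$. Thus $v^\infty=v_\pm$, and $v(t_i,x_i)\to v_\pm$. This proves (7.1).

*Step 2: the shift.* By (7.1), we can choose $X_1(t)$ such that

$$
\|U(t)-U^S(\cdot-\sigma t-X_1(t))\|_\infty\to0.
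$$

For large $t$ we have $|X_1(t)-X_0(t)|\le C$. Otherwise $|v(t)-v^S(\cdot-x_0(t))|\ge\delta/2$ on arbitrarily long intervals, which contradicts (4.9). By (4.10), $X_1(t)=O(\sqrt t)$, and $X_1$ has bounded increments over unit time intervals.

Apply (4.11) between $t$ and $t+\tau$, where $0\le\tau\le1$, with a cut-off of large fixed width centered at $X_1(t)$. The right side tends to zero, because $u+\sigma v\to u_++\sigma v_+$ uniformly. As in Lemma 4.6, it follows that

$$
\sup_{0\le\tau\le1}|X_1(t+\tau)-X_1(t)|\to0.
$$

Let $X$ be the piecewise linear function that agrees with $X_1$ at the integers. Then $X$ is Lipschitz, $\dot X\to0$, $X-X_1\to0$, and $X(t)=O(\sqrt t)$. This proves (1.7) and completes the proof of Theorem 1.1. ∎
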